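\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\eps{\varepsilon}
\def\a{\alpha}
\def\g{\gamma}
\def\Leb{\operatorname{Leb}}
\def\cL{\mathcal{L}}
\def\cQ{\mathcal{Q}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cG{\mathcal{G}}
\def\cS{\mathcal{S}}

\title{Minimal self-joinings for Kochergin flows on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For almost every rotation number, a Kochergin flow on the two-torus with one singularity has minimal self-joinings of all orders. The same holds for finitely many singularities in arbitrary position, under an open and dense condition on their leading coefficients.

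Without that condition, we show that every ergodic joining with an ergodic flow is either the product or a finite extension of that flow. This was previously known only for rotation numbers of bounded type, as a consequence of a Ratner property. We obtain it instead by estimating the dimension of the fibres of a joining in two ways.
\end{abstract}

\section{Introduction}

A flow has minimal self-joinings, a notion due to Rudolph \cite{Ru}, if copies of it can be coupled ergodically only in the obvious ways: independently, or by a shift of time. This property determines the centralizer and the factors of the flow \cite{JR}, and for a mixing flow it implies mixing of all orders. It is known for Chacon's map \cite{JRS}, for mixing systems of rank one \cite{Ry}, for certain horocycle flows \cite{Ra}, and for certain non-mixing singular flows in dimension two \cite{FL}.

The basic mixing area preserving flows on the torus are special flows over a rotation $x\mapsto x+\a$. The ceiling function has asymmetric logarithmic singularities for Arnol'd flows \cite{SK}, and power like singularities for Kochergin flows \cite{Ko}. Fayad and Kanigowski \cite{FK} proved that Arnol'd flows are mixing of all orders for almost every $\a$, and that Kochergin flows are mixing of all orders for $\a$ of bounded type. Their first result was extended to higher genus in \cite{KKU}. Kanigowski and Ravotti \cite{KR} then proved multiple mixing for Kochergin flows with one fixed point and every irrational $\a$, with polynomial rates for almost every $\a$. A proof that every mixing transformation is mixing of all orders has recently been announced \cite{OA}.

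The last two results do not describe the joinings of these flows. For Arnol'd flows, disjointness results were obtained in \cite{KLU}, and Zhai \cite{Zh} proved the minimal self-joining property for almost every $\a$. Zhai raised the same question for Kochergin flows, and pointed out that symmetric singularities might create non-trivial joinings. To our knowledge no Kochergin flow was known to have minimal self-joinings. Informally, we prove the following (see Theorems \ref{thm.fej} and \ref{thm.msj} for the exact statements).

\medskip
\noindent{\bf Theorem.} {\it Kochergin flows on the torus with one singularity, symmetric or not, have minimal self-joinings of all orders for a set of $\a$ of full Lebesgue measure that contains all numbers of bounded type.}
\medskip

To describe the method we recall some terminology. A \emph{joining} of flows $(T_t)$ on $(X,\mu)$ and $(S_t)$ on $(Y,\nu)$ is a $(T_t\times S_t)$-invariant probability measure $\rho$ with marginals $\mu$ and $\nu$. We write $\rho_y$ for its conditional measures on $X$, and call them the \emph{fibres} of $\rho$. A self-joining is \emph{off-diagonal} if it is the image of $\mu$ under $p\mapsto(p,T_tp)$ for some $t$.

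\begin{definition}{\em
An ergodic flow $(T_t)$ has the \emph{FEJ-property} (finite extension joinings) if, for every ergodic flow $(S_t)$ and every ergodic joining $\rho\neq\mu\otimes\nu$, almost every $\rho_y$ has finite support.

It has \emph{minimal self-joinings of all orders} if, in every ergodic joining of finitely many copies of it, the coordinates split into independent groups, and any two coordinates in one group are joined by an off-diagonal measure.}
\end{definition}

The results of \cite{FK} come from the FEJ-property, which is deduced there from a switchable version of Ratner's property \cite{Ra}. The proof in \cite{Zh} also starts from this property. It asks that \emph{every} pair of nearby points in a large set drift apart in a controlled way, in the future or in the past. For power like singularities this is available only in bounded type. A large partial quotient makes orbits nearly periodic, so a close passage to a singularity can separate two points abruptly in both directions of time.

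Our first idea is to give up all control at the scales where this happens. Since orbits are sheared polynomially, non-atomic fibres of a joining must have positive dimension. On the other hand, unless the joining is the product, its fibres cannot branch at a scale where the drift is controlled. For typical $\a$ nearly all scales are of this kind, so the fibres have dimension zero. The FEJ-property follows.

Next, given a self-joining with finite fibres, we follow a single typical orbit and compare it with itself after a long return of the first coordinate. We show that the second coordinate usually crosses the base exactly as many times as the first. The Birkhoff sums of the ceiling function then nearly agree at $w$ and $w+\beta$ for many $w$, where $\beta$ is the initial difference of the two base points. Their singularities make this impossible unless $\beta\in\Z\a$.

Several ingredients have well known antecedents. Ratner \cite{Ra} turned a bounded drift into extra invariance. She also used the fact that orbits stay apart longer than they stay together, which appears for Kochergin flows in \cite[Section 5]{FK}. The use of convexity goes back to \cite{Ko}, and the comparison of an orbit with itself to \cite{JRS}. Playing the dimension of conditional measures against extra invariance is in the spirit of \cite{Li}.

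\subsection{Power like singularities}

Let $\T=\R/\Z$, and let $\|x\|$ be the distance from $x\in\T$ to $0$.

\begin{definition}\label{def.f}{\em
Let $0<\g<1$. A function $f\in C^2(\T\setminus\{a_1,\dots,a_k\})$ with $\inf f>0$ has \emph{power like singularities of exponent $\g$} if $f''$ is bounded from below, the limits
\begin{equation}\label{asy}
A_i=\lim_{t\to0^+}t^{2+\g}f''(a_i+t),\qquad B_i=\lim_{t\to0^+}t^{2+\g}f''(a_i-t)
\end{equation}
exist and are finite, and $A_1>0$. We say that $a_1$ is \emph{distinguished} if
\begin{equation}\label{dist}
A_1\neq\sum_{i=2}^k e_iA_i\qquad\text{for all } e_2,\dots,e_k\in\{-1,0,1\}.
\end{equation}}
\end{definition}

Weaker power singularities and logarithmic ones are allowed; they have $A_i=B_i=0$. The reflection $x\mapsto-x$ exchanges the $A_i$ and the $B_i$. As in \cite{FFK,KR}, we prescribe the asymptotics of $f''$, whereas the arXiv version of \cite{FK} prescribes those of $f'$. Condition \eqref{dist} is automatic when $k=1$, and in general it excludes finitely many hyperplanes.

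Let $(q_n)_{n\geq0}$ be the denominators of the convergents of an irrational $\a$, and let $\ell_n=\log(q_{n+1}/q_n)$. Define
$$\cL=\Big\{\a\ :\ \sum_{i=0}^{n}\ell_i^2=O(n)\Big\}.$$

\begin{proposition}\label{prop.full}
The set $\cL$ has full Lebesgue measure and contains all numbers of bounded type.
\end{proposition}

We denote by $(T_t)$ the special flow over the rotation by $\a$ and under $f$.

\begin{theorem}\label{thm.fej}
Let $\a\in\cL$ and let $f$ have power like singularities of exponent $\g\in(0,1)$. Then $(T_t)$ is weakly mixing and has the FEJ-property.
\end{theorem}

In \cite{FK} the FEJ-property requires $\a$ of bounded type, a set of measure zero. It also requires a non-resonance condition on the positions of the strongest singularities. Here the positions are arbitrary.

\begin{theorem}\label{thm.msj}
Assume in addition that $a_1$ is distinguished. Then $(T_t)$ has minimal self-joinings of all orders.
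\end{theorem}

Some condition like \eqref{dist} is necessary: if $f$ has period $1/2$, the rotation by $1/2$ commutes with the flow.

\begin{corollary}
A flow as in Theorem \ref{thm.msj} commutes only with its own time maps and has no non-trivial proper factor. Any two such flows, possibly with different $\a$ and $\g$, are either isomorphic or disjoint.
\end{corollary}

\begin{proof}
The graph of a commuting automorphism carries an ergodic self-joining, which must be off-diagonal. So the flow is simple in the sense of \cite{JR}, with centralizer $\R$. By \cite{JR}, every non-trivial factor of a simple flow is the quotient by a compact subgroup of its centralizer, and two weakly mixing simple flows without a common non-trivial factor are disjoint. The group $\R$ has no non-trivial compact subgroup.
\end{proof}

For $\g$ close to $1$ and almost every $\a$, the smooth flows of \cite{FFK} have Lebesgue spectrum of countable multiplicity. Theorem \ref{thm.msj} therefore gives smooth flows on $\T^2$ with this spectrum and with minimal self-joinings. We do not treat Liouville rotation numbers, higher genus, or the logarithmic case of \cite{Zh}.

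\subsection{Plan of the paper}
Section \ref{sec.join} contains general facts on joinings of special flows. Section \ref{sec.birk} contains the estimates on Birkhoff sums. Theorem \ref{thm.fej} is proved in Section \ref{sec.fej} and Theorem \ref{thm.msj} in Section \ref{sec.msj}. The arithmetic of $\cL$ is treated in Appendix \ref{app}.

\section{Joinings of special flows}\label{sec.join}

After rescaling time we may assume that $f\geq1$. We discard the fibres over the countably many points of $\T$ whose orbits contain a singularity. For a function $g$ on $\T$ put
$$g^{(n)}(x)=\sum_{i=0}^{n-1}g(x+i\a)\quad(n\geq0),\qquad g^{(n)}(x)=-g^{(-n)}(x+n\a)\quad(n<0).$$
The flow acts on $X=\{(x,s):0\leq s<f(x)\}$, with normalized Lebesgue measure $\mu$, by
$$T_t(x,s)=(x+n\a,\ s+t-f^{(n)}(x)),\qquad\text{where } f^{(n)}(x)\leq s+t<f^{(n+1)}(x).$$
Let $X_0=\{(x,s)\in X: s<1\}$. The shear between nearby points is measured by
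$$\Delta_m(x,d)=f^{(m)}(x+d)-f^{(m)}(x).$$
Expanding $f^{(m+l)}(x)$ in two ways gives
\begin{equation}\label{comm}
f^{(m)}(x+l\a)-f^{(m)}(x)=\Delta_l(x,\delta)\qquad\text{if }\delta\equiv m\a \pmod 1.
\end{equation}

Let $(S_t)$ be a flow on $(Y,\nu)$. The map $(x,y,s)\mapsto((x,s),S_sy)$ identifies $(T_t\times S_t)$ with the special flow under $f(x)$ over
$$R(x,y)=(x+\a,\ S_{f(x)}y).$$
Hence a joining $\rho$ corresponds to an $R$-invariant probability measure $\hat\rho$ on $\T\times Y$ with first marginal Lebesgue measure, and $\hat\rho$ is ergodic if $\rho$ is. It also follows that the map
$$((x,s),y)\mapsto((x+\a,s),\ S_{f(x)}y),$$
which we again call $R$, preserves the restriction of $\rho$ to $X_0\times Y$.

Every flow has a continuous model on a compact metric space \cite{Va}. Take such a model for $(S_t)$, and let $\rho$ be an ergodic joining. Fix a countable algebra generating the Borel sets of $X$. Let $\Gamma$ be the set of $(p,y)$ at which the time averages of $1_A\otimes g$ converge to $\int 1_A\otimes g\,d\rho$, for all $A$ in this algebra and all $g\in C(Y)$. Then $\Gamma$ is $(T_t\times S_t)$-invariant and $\rho(\Gamma)=1$.

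\begin{lemma}\label{lem.gen}
Assume that $(T_t)$ is weakly mixing and $\rho\neq\mu\otimes\nu$. If $(p,y)$ and $(p,S_\sigma y)$ both belong to $\Gamma$, then $\sigma=0$.
\end{lemma}

\begin{proof}
The averages of $1_A\otimes g$ at the second point are those of $1_A\otimes(g\circ S_\sigma)$ at the first. So $\rho$ is invariant under $\mathrm{Id}\times S_\sigma$, and hence under $T_{-\sigma}\times\mathrm{Id}$. If $\sigma\neq0$, then $T_{-\sigma}$ is ergodic, thus disjoint from the identity, and $\rho$ is the product.
\end{proof}

The passage from order two to all orders for flows is due to Ryzhikov (see \cite{RT}). We include the argument in the case we need.

\begin{proposition}\label{prop.all}
Let $(T_t)$ be a weakly mixing flow with the FEJ-property. If each of its ergodic two-fold self-joinings is the product or off-diagonal, then it has minimal self-joinings of all orders.
\end{proposition}

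\begin{proof}
We use a compact continuous model of $(T_t)$. In an ergodic self-joining, any two coordinates are independent or differ by a time shift. So it suffices to show that a pairwise independent ergodic self-joining $\rho$ of order $n\geq3$ is the product. Take a counterexample with $n$ minimal. Then any $n-1$ coordinates are independent.

View $\rho$ as a joining of the last copy with the product flow on $Y=X^{n-1}$, $\nu=\mu^{\otimes(n-1)}$. Its fibres $\rho_y$ are finitely supported. Let $Q_t$ act on $Y$ by $T_t$ in the first coordinate only, and put
$$\lambda_t=\int\rho_y\otimes\rho_{Q_ty}\,d\nu(y).$$
These are self-joinings of the flow, and $\lambda_t(A\times B)$ is continuous in $t$. Since $\lambda_0$ charges the diagonal, $\lambda_t\neq\mu\otimes\mu$ for some $t\neq0$.

By hypothesis, this $\lambda_t$ charges the set of pairs lying on one orbit. Hence there are $y,p,\sigma$ such that $(y,p)$ and $(Q_ty,T_\sigma p)$ are both generic for $\rho$. Therefore $\rho$ is invariant under $Q_t\times T_\sigma$.

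If $\sigma\neq0$, this map is ergodic on the independent pair formed by the first and last coordinates, and it fixes the other coordinates. If $\sigma=0$, it is ergodic on the first coordinate and fixes the others. In both cases the moving coordinates are independent of the fixed ones, so $\rho$ is the product.
\end{proof}

\section{Birkhoff sums of functions with power like singularities}\label{sec.birk}

From now on $\a\in\cL$ and $f$ is as in Definition \ref{def.f}. The letter $C$ denotes constants that may change from line to line. We use the standard facts
$$q_{n+2}\geq2q_n,\qquad \|q_n\a\|<\frac1{q_{n+1}},\qquad \|l\a\|>\frac1{2q_{n+1}}\quad(0<|l|<q_{n+1}).$$
We also use that any $q_n$ consecutive points of an orbit meet every open arc of length $2/q_n$. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem.arith}
\begin{enumerate}
\item[(a)] We have $q_{n+1}=q_n^{1+o(1)}$. As $L\to\infty$, $\|l\a\|\geq L^{-1-o(1)}$ for $0<|l|\leq L$.
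\item[(b)] As $L\to\infty$, $|g^{(n)}(x)-n\int g|\leq L^{o(1)}\operatorname{Var}g$ uniformly for $|n|\leq L$, $x\in\T$ and $g$ of bounded variation.
\item[(c)] There is an infinite set of indices $n$ along which, for each fixed $i\in\Z$, the ratio $q_{n+i}/q_n$ stays bounded away from $0$ and $\infty$.
\end{enumerate}
\end{lemma}

Write $|x|_*=\min_i\|x-a_i\|$. By \eqref{asy} and integration,
$$|f''(x)|\leq C|x|_*^{-2-\g},\qquad |f'(x)|\leq C|x|_*^{-1-\g},\qquad f(x)\leq C|x|_*^{-\g}.$$

\begin{lemma}\label{lem.shear}
Let $n$ be large and $q_n\leq|m|\leq q_n^{3/2}$. Let $0\leq L_-<L_+\leq\infty$ and $h>0$. There is a union $V$ of at most $4k|m|$ arcs with
$$\Leb(V)\leq C|m|\Big(L_-q_n^{-2-\g}+L_+^{-1/(1+\g)}+h\Big),$$
such that $L_-|d|\leq|\Delta_m(x,d)|\leq L_+|d|$ whenever $x\notin V$ and $0<|d|\leq h$.
\end{lemma}

By Lemma \ref{lem.arith}(a), every large $|m|$ is covered, with $q_n=|m|^{1-o(1)}$.

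\begin{proof}
Since $\Delta_{-m}(x,d)=-\Delta_m(x-m\a,d)$, we may assume $m>0$. The function $f^{(m)}$ has at most $km$ singular points. For any other $x$, one of the points $x+i\a$, $0\leq i<m$, lies in $(a_1,a_1+2/q_n)$. As $A_1>0$ and $f''$ is bounded below, there is $c_*>0$ with
\begin{equation}\label{convex}
(f^{(m)})''(x)\geq\tfrac12A_1(q_n/2)^{2+\g}-Cm\geq c_*q_n^{2+\g}.
\end{equation}
Thus $(f^{(m)})'$ is increasing between consecutive singular points.

Let $V_0$ consist of the singular points and the points where $|(f^{(m)})'|\notin[L_-,L_+]$. It is a union of at most $4km$ arcs, possibly degenerate. By \eqref{convex}, the set where $|(f^{(m)})'|<L_-$ has measure at most $2kmL_-/(c_*q_n^{2+\g})$.

If $L_+<\infty$, put $t=L_+^{-1/(1+\g)}$. Outside a set of measure $2kmt$, all the points $x+i\a$, $0\leq i<m$, satisfy $|x+i\a|_*\geq t$. There $|(f^{(m)})'|$ is bounded by the $m$-th Birkhoff sum of $|f'|1_{\{|\cdot|_*\geq t\}}$, whose integral is at most $Cmt^{-\g}$. By Markov's inequality, the set where $|(f^{(m)})'|>L_+$ has measure at most $Cmt$.

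Take for $V$ the closed $h$-neighbourhood of $V_0$, and apply the mean value theorem.
\end{proof}

\begin{lemma}\label{lem.wm}
The flow $(T_t)$ is weakly mixing.
\end{lemma}

\begin{proof}
An eigenvalue $\omega\neq0$ gives a measurable $\psi$ on $\T$ with $|\psi|=1$ and $\psi(x+\a)=e^{2\pi i\omega f(x)}\psi(x)$. Then
$$\int e^{2\pi i\omega f^{(q_n)}(x)}dx=\int\psi(x+q_n\a)\overline{\psi(x)}\,dx\longrightarrow1.$$
Apply van der Corput's second derivative estimate, with \eqref{convex}, on each of the at most $kq_n$ arcs of continuity. It bounds the left side by $Cq_n\cdot q_n^{-1-\g/2}$, which tends to $0$.
\end{proof}

Put $W(L)=(L+2)\log^2(L+2)$ and, for $c>0$,
$$G_c=\{x\in\T:\ |x+i\a|_*\geq c/W(|i|)\text{ for all }i\in\Z\}.$$
Since $\sum1/W(|i|)<\infty$, we have $\Leb(G_c)\to1$ as $c\to0$.

\begin{lemma}\label{lem.reg}
Fix $c>0$. As $L\to\infty$, uniformly for $x\in G_c$ and $|n|\leq L$:
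\begin{enumerate}
\item[(a)] $|f^{(n)}(x)-n\int f|\leq L^{\g+o(1)}$;
\item[(b)] $|\Delta_n(x,d)|\leq|d|\,L^{1+\g+o(1)}$ if $|d|\leq c/(2W(L))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h=c/(2W(L))=L^{-1+o(1)}$. For $\xi$ within $h$ of $x$ and $|i|\leq L$, we have $|\xi+i\a|_*\geq h$. So $f$ and $f'$ may be replaced by $0$ on $\{|\cdot|_*<h\}$.

The truncated $f$ has variation at most $Ch^{-\g}$, and its integral differs from $\int f$ by at most $Ch^{1-\g}$. The truncated $|f'|$ has variation at most $Ch^{-1-\g}$ and integral at most $Ch^{-\g}$. Both claims follow from Lemma \ref{lem.arith}(b).
\end{proof}

We say that $d$ is \emph{of scale} $r\in\N$ if $2^{-r-1}<|d|\leq2^{-r}$. The next lemma gives a bounded non-zero drift at most scales. The one after it says that, at every scale, nearby orbits separate and do not soon meet again.

\begin{lemma}\label{lem.good}
For every $\eps>0$ there are $\Lambda>0$ and $\cG\subset\N$ with the following properties. For large $J$, at most $\eps J$ integers of $[1,J]$ lie outside $\cG$. For each $r\in\cG$ there are $m_r\in\N$ and a set $V'_r$ with $\Leb(V'_r)\leq\eps$ such that
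$$2\leq|\Delta_{m_r}(x,d)|\leq\Lambda\qquad\text{for $x\notin V'_r$ and $d$ of scale $r$.}$$
\end{lemma}

\begin{proof}
Let $\tau>0$ be small and $D\geq1$ large. Let $n=n(r)$ be the least index with $\tau q_n^{1+\g}\geq2^{r+2}$. Let $\cG$ consist of the sufficiently large $r$ with $\ell_{n(r)-1}\leq D$. For $r\in\cG$,
$$2^{r+2}\leq\tau q_n^{1+\g}\leq e^{2D}2^{r+2}.$$
Apply Lemma \ref{lem.shear} with $m=m_r=q_n$, $L_-=\tau q_n^{1+\g}$, $L_+=(q_n/\tau)^{1+\g}$ and $h=2^{-r}$. The exceptional set has measure at most $C(2\tau+q_n2^{-r})$. This is at most $\eps$ if $\tau$ is small and $r$ is large. Outside it, the required bounds hold with $\Lambda=4e^{2D}\tau^{-2-\g}$.

For large $r$ we have $n(r)\leq3r$. Each large $n$ equals $n(r)$ for at most $1+3\ell_{n-1}$ values of $r$. So the number of $r\leq J$ outside $\cG$ is at most
$$O(1)+\sum_{n\leq3J,\ \ell_{n-1}>D}4\ell_{n-1}\leq O(1)+\frac4D\sum_{n\leq3J}\ell_{n-1}^2.$$
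Since $\a\in\cL$, this is at most $\eps J$ for large $J$, once $D$ is large enough.
\end{proof}

Fix $\kappa=\min(\g,1-\g)/10$.

\begin{lemma}\label{lem.wander}
For every large $r$ there are $M_r,I_r\in\N$ and $V_r\subset\T$ with
$$I_r\geq2^{\kappa r/2},\qquad(I_rM_r)^{1+\g}\leq2^{(1+2\kappa)r},\qquad\Leb(V_r)\leq2^{-\kappa r/3},$$
and with the following property. If $x\notin V_r$, $d$ is of scale $r$, $1\leq i\leq I_r$, and $l\in\Z$ satisfies $\|l\a\|\leq2^{1-r}$, then
$$\big|f^{(iM_r+l)}(x+d)-f^{(iM_r)}(x)\big|>3.$$
\end{lemma}

\begin{proof}
Put $h=2^{-r}$, $M_r=\lceil h^{-(1+\kappa)/(1+\g)}\rceil$ and $I_r=\lceil h^{-\kappa/2}\rceil$. The first two bounds hold for large $r$. For each $m=iM_r$, $1\leq i\leq I_r$, apply Lemma \ref{lem.shear} with $L_-=8/h$ and $L_+=h^{-3/2}$. The exceptional set has measure at most
$$h^{\kappa-o(1)}+CI_r\big(h^{(1/2-\kappa)/(1+\g)}+h^{(\g-\kappa)/(1+\g)}\big)\leq h^{\kappa-o(1)},$$
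because both exponents in the bracket are at least $4\kappa$. Let $V_r$ be the union of these $I_r$ sets. Its measure is at most $h^{\kappa/2-o(1)}\leq h^{\kappa/3}$.

For $x\notin V_r$ and $d$ of scale $r$ we get $4<|\Delta_m(x,d)|\leq h^{-1/2}$. The quantity to be estimated is
$$\Delta_m(x,d)+f^{(l)}(x+d+m\a).$$
If $l=0$ we are done. Otherwise $\|l\a\|\leq2h$ and Lemma \ref{lem.arith}(a) give $|l|\geq h^{-1/2}+4$ for large $r$. Since $f\geq1$, we have $|f^{(l)}|\geq|l|$, and the claim follows.
\end{proof}

\section{FEJ-property for Kochergin flows}\label{sec.fej}

We write $p=(x,s)$ and $p'=(x',s')$ for points of $X$, and set
$$U_r=\{(p,p')\in X_0\times X_0:\ 2^{-r-1}<\|x-x'\|\leq2^{-r}\}.$$
Theorem \ref{thm.fej} follows from two opposite estimates.

\begin{proposition}\label{prop.upper}
Every self-joining $\lambda$ of $(T_t)$ satisfies $\lambda(U_r)\leq2\cdot2^{-\kappa r/3}$ for all large $r$.
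\end{proposition}

\begin{proposition}\label{prop.lower}
Let $\rho\neq\mu\otimes\nu$ be an ergodic joining of $(T_t)$ with an ergodic flow $(S_t)$, and let $\lambda=\int\rho_y\otimes\rho_y\,d\nu(y)$. For every $\tau>0$ and all large $J$,
$$\lambda\{(p,p')\in X_0\times X_0:\ \|x-x'\|\leq2^{-J}\}\geq2^{-\tau J}.$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm.fej}]
Weak mixing is Lemma \ref{lem.wm}. Let $\rho$ and $\lambda$ be as in Proposition \ref{prop.lower}; note that $\lambda$ is a self-joining of $(T_t)$. The function $(p,y)\mapsto\rho_y(\{p\})$ is invariant, hence constant $\rho$-almost everywhere. If the constant is positive, the fibres are finitely supported and we are done.

Suppose it is zero. Then for $\lambda$-almost every $(p,p')$ we have $p\neq p'$, and there is $y$ with $(p,y),(p',y)\in\Gamma$. If $x=x'$, then $p'=T_\sigma p$ with $\sigma\neq0$, so $(p,S_{-\sigma}y)\in\Gamma$. This contradicts Lemma \ref{lem.gen}. Hence $\lambda\{x=x'\}=0$.

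The measure in Proposition \ref{prop.lower} therefore equals $\sum_{r\geq J}\lambda(U_r)$, which is at most $C2^{-\kappa J/3}$ by Proposition \ref{prop.upper}. Taking $\tau<\kappa/3$ gives a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop.upper}}

Let $U'=U_r\cap\{x\notin V_r\}$. The first marginal of $\lambda$ is $\mu$, so $\lambda(U_r\setminus U')\leq\Leb(V_r)$.

We use the map $R$ of Section \ref{sec.join} with $S_t=T_t$. Let $(p,p')\in U'$, write $x'=x+d$ with $d$ of scale $r$, and let $m=iM_r$ with $1\leq i\leq I_r$. For some $l\in\Z$,
$$R^m(p,p')=\Big((x+m\a,\,s),\ \big(x+d+(m+l)\a,\ s'+f^{(m)}(x)-f^{(m+l)}(x+d)\big)\Big).$$
If this pair were in $U_r$, we would have $\|l\a\|\leq2^{1-r}$ and $|f^{(m)}(x)-f^{(m+l)}(x+d)|<1$. Lemma \ref{lem.wander} excludes this.

So the sets $R^{iM_r}U'$, $0\leq i\leq I_r$, are pairwise disjoint. They have equal measure, whence $\lambda(U')\leq1/I_r\leq2^{-\kappa r/2}$. \qed

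\subsection{Proof of Proposition \ref{prop.lower}}

Let $\rho_0$ be the normalized restriction of $\rho$ to $X_0\times Y$. It is $R$-invariant, and $x$ is uniformly distributed under it. Fix a small $\eps>0$, and take $\Lambda,\cG,m_r,V'_r$ from Lemma \ref{lem.good}. Choose $K\subset\Gamma\cap(X_0\times Y)$ with $\rho_0(K)>1-\eps$, compact for the product topology of $\T\times[0,1)\times Y$. For $r\in\cG$ put
$$Z_r=\{(p,y)\in X_0\times Y:\ x\in V'_r\ \text{ or }\ R^{m_r}(p,y)\notin K\}.$$
Then $\rho_0(Z_r)\leq2\eps$.

\begin{lemma}\label{lem.branch}
For all large $r\in\cG$ the following holds. If $(p,y)$ and $(p',y)$ lie in $(X_0\times Y)\setminus Z_r$, then $(p,p')\notin U_r$.
\end{lemma}

\begin{proof}
Suppose this fails for infinitely many $r$. The images of the two points under $R^{m_r}$ lie in $K$. They have the form
$$((x_r,s_r),y_r)\quad\text{and}\quad((x_r+d_r,s'_r),S_{\sigma_r}y_r),$$
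where $d_r$ is of scale $r$ and $\sigma_r=\Delta_{m_r}(x,d_r)$. Thus $2\leq|\sigma_r|\leq\Lambda$.

Passing to a limit gives points $((\bar x,\bar s),\bar y)$ and $((\bar x,\bar s'),S_\sigma\bar y)$ of $K$ with $|\sigma|\geq2$. Flowing the second for time $\bar s-\bar s'$ shows that $((\bar x,\bar s),S_{\sigma+\bar s-\bar s'}\bar y)\in\Gamma$. Since $|\bar s-\bar s'|<1$, this contradicts Lemma \ref{lem.gen}.
\end{proof}

Set $Z_r=X_0\times Y$ for $r\notin\cG$, and also for the finitely many $r\in\cG$ not covered by the lemma. For large $J$ we have $\sum_{r\leq J}\rho_0(Z_r)\leq4\eps J$. Let $E$ be the set of points of $X_0\times Y$ that lie in at most $8\eps J$ of the sets $Z_1,\dots,Z_J$. By Markov's inequality, $\rho_0(E)\geq1/2$.

Fix $y$ and $\cS\subset\{1,\dots,J\}$. Consider the base points $x$ of those $p\in X_0$ for which $\{r\leq J:(p,y)\in Z_r\}=\cS$. By Lemma \ref{lem.branch}, no distance between two of them is of scale $r$ if $r\leq J$ and $r\notin\cS$.

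We subdivide this set successively for $r=1,\dots,J$, starting from the fact that its diameter is at most $1/2$. If $r\notin\cS$, a piece of diameter at most $2^{-r}$ already has diameter at most $2^{-r-1}$. If $r\in\cS$, such a piece splits into at most four pieces of diameter at most $2^{-r-1}$. Hence the set is covered by $4^{\#\cS}$ arcs of length $2^{-J}$.

It follows that the base points of $E_y=\{p:(p,y)\in E\}$ are covered by at most
$$N_J=4^{8\eps J}\sum_{i\leq8\eps J}\binom Ji$$
arcs of length $2^{-J}$. If $\eps$ is small enough in terms of $\tau$, then $N_J\leq2^{\tau J/2}$. Two applications of the Cauchy--Schwarz inequality show that the measure in the proposition is at least
$$\frac1{N_J}\int\rho_y(E_y)^2\,d\nu(y)\geq\frac{\rho(E)^2}{N_J}\geq\frac{\mu(X_0)^2}4\,2^{-\tau J/2}.$$
This exceeds $2^{-\tau J}$ for large $J$. \qed

\section{Self-joinings of Kochergin flows}\label{sec.msj}

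Let $\eta=(1-\g)/10$, so that $\kappa\leq\eta$. We shall use the elementary inequalities
\begin{equation}\label{expo}
\g(1+2\kappa)(1+\eta)\leq\g+4\eta<1,\qquad \g(1+\g)(1+\eta)-1<\g.
\end{equation}
The second is equivalent to $(1+\g)(\g-1+\eta\g)<0$. For $\beta\in\T$ put
$$\Phi^\beta_m(w)=f^{(m)}(w+\beta)-f^{(m)}(w).$$
The first proposition below says that a non-trivial self-joining makes $\Phi^\beta_m$ small on a large set. The second says that this cannot happen.

\begin{proposition}\label{prop.small}
Let $\rho$ be an ergodic self-joining of $(T_t)$ that is neither the product nor off-diagonal. Then there are $\beta\in\T\setminus\Z\a$, $x\in\T$, $\g'<\g$ and $c_0>0$ with the following property. For every infinite set $\cQ$ of denominators of $\a$, there is $j\geq1$ such that for infinitely many $q\in\cQ$, with $N=\lceil q^{1+\eta}\rceil$,
$$\#\{0\leq n<2N:\ |\Phi^\beta_{jq}(x+n\a)|\leq q^{\g'}\}\geq c_0N.$$
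\end{proposition}

\begin{proposition}\label{prop.large}
Assume that $a_1$ is distinguished, and let $\beta\in\T\setminus\Z\a$. There is an infinite set $\cQ$ of denominators of $\a$ with the following property. For all $j\geq1$, $\g'<\g$ and $\eps>0$, and all large $q\in\cQ$, the set
$$F_q=\{w\in\T:\ |\Phi^\beta_{jq}(w)|\leq q^{\g'}\}$$
is covered by at most $q\log q$ arcs of total length at most $\eps$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm.msj}]
By Theorem \ref{thm.fej} and Proposition \ref{prop.all}, it suffices to show that no $\rho$ as in Proposition \ref{prop.small} exists. Given such a $\rho$, take $\beta,x,\g',c_0$ from that proposition. Take $\cQ$ from Proposition \ref{prop.large}, and then the corresponding $j$.

Apply Lemma \ref{lem.arith}(b) to the indicator of each arc covering $F_q$. The number of $n\in[0,2N)$ with $x+n\a\in F_q$ is at most
$$2\eps N+N^{o(1)}q\log q=(2\eps+o(1))N.$$
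For $\eps<c_0/2$ this is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop.small}}

\paragraph{Choice of an orbit.}
We work with the ergodic $R$-invariant measure $\hat\rho$ on $\T\times X$, whose points we write as $(x,(y,s))$. The set $\{y-x\in\Z\a\}$ is $R$-invariant. If it had full measure, $\rho$-almost every pair would have the form $(p,T_tp)$. The time $t$ would be an invariant function of the pair, hence constant, and $\rho$ would be off-diagonal. So $y-x\notin\Z\a$ almost everywhere.

Replacing $\rho$ by its image under $\mathrm{Id}\times T_t$ for a suitable $t$, we may assume that $\hat\rho(\T\times X_0)>0$. By Theorem \ref{thm.fej}, with the two coordinates exchanged, the conditional measures of $\hat\rho$ given $x$ are finitely supported. Selecting an atom measurably, we find a compact set $K\subset\T\times X_0$ with $\hat\rho(K)>0$ that has at most one point over each $x$. Being compact, $K$ is the graph of a uniformly continuous function of $x$.

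The distribution of $y$ under $\hat\rho$ is absolutely continuous. Indeed, if $A\subset\T$ is null, the part of $X$ over $A+\Z\a$ is flow-invariant and $\mu$-null. Also $\sum_r\Leb(V_r)<\infty$. After shrinking $K$ we may therefore assume that, for some $c$ and $r_0$,
\begin{equation}\label{K}
x,y\in G_c\quad\text{and}\quad y\notin\bigcup_{r\geq r_0}V_r\qquad\text{for all }(x,(y,s))\in K.
\end{equation}

Choose $z=(x,(y,s))\in K$ such that $\beta=y-x\notin\Z\a$ and the set $\cN=\{n\geq0:R^nz\in K\}$ has density $\hat\rho(K)$. Write
$$R^nz=(x_n,(y_n,s_n)),\qquad x_n=x+n\a,\qquad y_n=y+n^*\a,$$
where $n^*$ counts the crossings of the base by the second coordinate. For $n<\tilde n$ in $\cN$,
\begin{equation}\label{clock}
\big|f^{(\tilde n-n)}(x_n)-f^{(\tilde n^*-n^*)}(y_n)\big|=|s_{\tilde n}-s_n|<1.
\end{equation}
On $G_c$ we have $L\leq f^{(L)}\leq CL$ for all $L\geq1$, by Lemma \ref{lem.reg}(a). Hence $n\mapsto n^*$ is strictly increasing on $\cN$, and
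\begin{equation}\label{bilip}
C^{-1}(\tilde n-n)\leq\tilde n^*-n^*\leq C(\tilde n-n).
\end{equation}
Since $0\in\cN$, \eqref{clock} and Lemma \ref{lem.reg}(a) also give
\begin{equation}\label{dev}
|n^*-n|\leq N^{\g+o(1)}\qquad\text{for }n\in\cN,\ n\leq3N,\text{ as }N\to\infty.
\end{equation}

\paragraph{Choice of a return time.}
Let $J=\lceil3/\hat\rho(K)\rceil$, let $q\in\cQ$ be large, and let $N=\lceil q^{1+\eta}\rceil$. Each of the $J$ sets
$$\{0\leq n<N:\ n+iq\in\cN\},\qquad0\leq i<J,$$
has $(\hat\rho(K)+o(1))N$ elements. By inclusion--exclusion, two of them share at least $N/J^2$ elements. So there is $1\leq j<J$ such that, with $m=jq$, the set
$$\cP=\{0\leq n<2N:\ n\in\cN,\ n+m\in\cN\}$$
has at least $N/J^2$ elements. We pass to an infinite subset of $\cQ$ on which $j$ is constant, and let $q\to\infty$ in it. Let $\delta\equiv m\a\pmod1$ with $|\delta|\leq j/q$.

For $n\in\cP$ define $l_n\in\Z$ and $d_n\in(-1/2,1/2]$ by
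$$(n+m)^*=n^*+m+l_n,\qquad d_n\equiv y_{n+m}-y_n\equiv\delta+l_n\a\pmod 1.$$
By \eqref{dev}, $|l_n|\leq N^{\g+o(1)}$. Since $x_{n+m}=x_n+\delta$ and $K$ is a uniformly continuous graph, $\max_{n\in\cP}|d_n|\to0$.

\begin{lemma}\label{lem.sync}
We have $\#\{n\in\cP:\ l_n\neq0\}=o(N)$.
\end{lemma}

\begin{proof}
If $l_n\neq0$, Lemma \ref{lem.arith}(a) gives $\|l_n\a\|\geq N^{-\g-o(1)}$. This is much larger than $|\delta|$, because $\g(1+\eta)<1$. Hence $|d_n|\geq N^{-\g-o(1)}$.

Let $\cP_r$ be the set of $n\in\cP$ with $l_n\neq0$ and $d_n$ of scale $r$. It can be non-empty only if $2^r\leq N^{\g+o(1)}$ and $r\geq r(q)$, where $r(q)\to\infty$. For such $r$, Lemma \ref{lem.wander} gives
\begin{equation}\label{IM}
(I_rM_r)^{1+\g}\leq q^{\g(1+2\kappa)(1+\eta)+o(1)},
\end{equation}
and the exponent is less than $1$ by \eqref{expo}.

We claim that there are no $n,\tilde n\in\cP_r$ with $\tilde n^*-n^*=iM_r$ and $1\leq i\leq I_r$. Suppose there were. By \eqref{bilip}, $0<\tilde n-n\leq CI_rM_r$. Since $x_n\in G_c$ and $|\delta|\leq j/q$, \eqref{IM} and Lemma \ref{lem.reg}(b) give
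$$|f^{(\tilde n-n)}(x_n+\delta)-f^{(\tilde n-n)}(x_n)|\leq1.$$
Apply \eqref{clock} to the pairs $(n,\tilde n)$ and $(n+m,\tilde n+m)$. With $l=l_{\tilde n}-l_n$, we obtain
$$\big|f^{(iM_r+l)}(y_n+d_n)-f^{(iM_r)}(y_n)\big|\leq3.$$
But $l\a\equiv d_{\tilde n}-d_n$, so $\|l\a\|\leq2^{1-r}$, and $y_n\notin V_r$ by \eqref{K}. This contradicts Lemma \ref{lem.wander} and proves the claim.

Consequently the sets $\{n^*+iM_r:n\in\cP_r\}$, $0\leq i\leq I_r$, are pairwise disjoint. Each has $\#\cP_r$ elements, and all lie in $[0,CN]$. So $\#\cP_r\leq CN/I_r\leq CN2^{-\kappa r/2}$. Summing over $r\geq r(q)$ finishes the proof.
\end{proof}

For large $q$, at least $N/(2J^2)$ elements $n\in\cP$ thus have $l_n=0$. For these, \eqref{clock} gives $|f^{(m)}(x_n)-f^{(m)}(y_n)|<1$. Moreover $x_n+\beta=y_n+(n-n^*)\a$. By \eqref{comm}, \eqref{dev} and Lemma \ref{lem.reg}(b), which applies because $\g(1+\eta)<1$,
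$$|f^{(m)}(x_n+\beta)-f^{(m)}(y_n)|=|\Delta_{n-n^*}(y_n,\delta)|\leq q^{\g(1+\g)(1+\eta)-1+o(1)}.$$
By \eqref{expo} we can choose $\g'\in(0,\g)$ larger than $\g(1+\g)(1+\eta)-1$. Then $|\Phi^\beta_m(x_n)|\leq q^{\g'}$ for all these $n$ when $q$ is large. This proves the proposition with $c_0=1/(2J^2)$. \qed

\subsection{Proof of Proposition \ref{prop.large}}

We measure the distance from $\beta$ to the orbit of $0$, at time $q_n$, by
$$u_n=\min_{b\in\Z}\ \max\Big(\frac{|b|}{q_n},\ q_n\|\beta-b\a\|\Big).$$
Since $\beta\notin\Z\a$, every $u_n$ is positive. There are two cases.

\subsubsection{The case $\inf_nu_n=0$}

Let $n\to\infty$ along a subsequence on which $u_n\to0$. Write $\beta\equiv\theta+b\a$ with $|b|\leq u_nq_n$ and $0<|\theta|\leq u_n/q_n$. As $\theta\to0$ and $\beta\notin\Z\a$, we have $|b|\to\infty$. Put
$$\zeta=\max\big(\sqrt{u_n},\ 1/\log q_n\big),$$
which tends to $0$. Let $q$ and $q^+$ be the consecutive denominators with
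$$q\leq\zeta/|\theta|<q^+.$$
Since $\zeta\geq u_n$, we have $q\geq q_n$. Let $\cQ$ be the set of denominators $q$ obtained in this way.

Fix $j$. Let $m=jq$ and $\delta\equiv m\a\pmod 1$ with $|\delta|\leq j/q^+$. Then
$$q|\theta|\leq\zeta,\qquad|b|\leq u_nq,\qquad|b\delta|\leq ju_n,\qquad|\delta|\leq j|\theta|/\zeta.$$
By \eqref{comm},
$$\Phi_m^\beta(w)=\Delta_m(w,\theta)+\Delta_b(w+\theta,\delta).$$

Fix a small $\tau>0$. Apply Lemma \ref{lem.shear} to $m$, with $L_-=\tau q^{1+\g}$, $L_+=\infty$ and $h=|\theta|$. Outside $O(q)$ arcs of total length at most $Cj(\tau+\zeta)$, we get
$$|\Delta_m(w,\theta)|\geq\tau q^{1+\g}|\theta|.$$
Apply it also to $b$, with $L_-=0$, $L_+=(|b|/\tau)^{1+\g}$ and $h=|\delta|$. Outside $O(q)$ arcs of total length at most $C(\tau+ju_n)$, we get
$$|\Delta_b(w+\theta,\delta)|\leq\Big(\frac{u_nq}\tau\Big)^{1+\g}\frac{j|\theta|}\zeta\leq j\tau^{-1-\g}\sqrt{u_n}\;q^{1+\g}|\theta|.$$
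The second bound is negligible compared with the first. Hence, outside all these arcs and for large $q$,
$$|\Phi^\beta_m(w)|\geq\frac\tau2\,q^{1+\g}|\theta|\geq\frac\tau2\,\frac{\zeta q^{1+\g}}{q^+}\geq q^{\g-o(1)}.$$
Here we used $\zeta\geq1/\log q$ and Lemma \ref{lem.arith}(a). So the arcs cover $F_q$. Their total length is less than $\eps$ if $\tau$ is small and $q$ is large.

\subsubsection{The case $\inf_nu_n>0$}

Let $c_1\in(0,1]$ be a lower bound for the $u_n$. Let $\cQ$ consist of the denominators $q=q_n$ given by Lemma \ref{lem.arith}(c). Fix $j$, let $m=jq$, and write $\Phi=\Phi_m^\beta$. The singular points of $f^{(m)}$ form the sets
$$\Sigma_h=\{a_h-i\a:\ 0\leq i<m\},\qquad1\leq h\leq k,$$
and those of $f^{(m)}(\cdot+\beta)$ form the sets $\Sigma_h-\beta$.

\begin{lemma}\label{lem.unmatched}
There are $c_2,c_3,L>0$ such that for all large $q\in\cQ$:
\begin{enumerate}
\item[(a)] the points of each $\Sigma_h$ are $c_2/q$-separated;
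\item[(b)] every arc of length $L/q$ contains a point of $\Sigma_1$ at distance at least $c_3/q$ from $\Sigma_1-\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a fixed large $i_0$ we have $q_{n+i_0}>2m$ and $q_{n-i_0}\leq c_1q$. Both denominators are comparable to $q$ by the choice of $\cQ$. The first inequality gives $c_2>0$ with $\|l\a\|\geq c_2/q$ for $0<|l|\leq2m$. This proves (a).

Let $c_3=\min(c_1,c_2/2)$. The distance between $a_1-i\a$ and $a_1-i'\a-\beta$ is $\|\beta-(i-i')\a\|$. At most one $b$ with $|b|<m$ satisfies $\|\beta-b\a\|<c_3/q$. If there is none, every point of $\Sigma_1$ is at distance at least $c_3/q$ from $\Sigma_1-\beta$.

If there is one, then $|b|\geq c_1q$, because $u_n\geq c_1$. The same distance bound then holds for every $a_1-i\a\in\Sigma_1$ with $i-b\notin[0,m)$.

In both cases the bound holds for $q_{n-i_0}$ consecutive values of $i$. These points meet every open arc of length $2/q_{n-i_0}$, which proves (b).
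\end{proof}

Cut $\T$ into $q$ equal half-open arcs, and cut each of them into $\lfloor\log q\rfloor$ equal half-open subarcs. It suffices to show that the total length of the subarcs meeting $F_q$ tends to $0$. Suppose instead that it is at least $\eps$ along a subsequence. Then in one of the arcs, say $[w_q,w_q+1/q)$, a proportion at least $\eps$ of the subarcs meet $F_q$.

Use the coordinate $\xi\in\R$ given by $w=w_q+\xi/q$. After passing to a further subsequence, we may assume the following.
\begin{itemize}
\item The closures of the sets $\{\xi\in[0,1):w\in F_q\}$ converge in the Hausdorff metric to a compact set $F$.
\item The sets $\{\xi:w\in\Sigma_h\}$ and $\{\xi:w\in\Sigma_h-\beta\}$ converge locally to $c_2$-separated subsets $P_h$ and $P'_h$ of $\R$.
\end{itemize}
Every neighbourhood of $F$ eventually contains the rescaled subarcs that meet $F_q$. Therefore $\Leb(F)\geq\eps$.

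Let $P=\bigcup_h(P_h\cup P'_h)$, a locally finite set. For $a\in P$ put
$$A(a)=\sum_{h=1}^kA_h\big(1_{P'_h}(a)-1_{P_h}(a)\big),\qquad B(a)=\sum_{h=1}^kB_h\big(1_{P'_h}(a)-1_{P_h}(a)\big).$$
Let $\varphi_q(\xi)=q^{-\g}\Phi(w_q+\xi/q)$.

\begin{lemma}\label{lem.limit}
The functions $\varphi_q''$ converge locally uniformly on $\R\setminus P$ to
$$H(\xi)=\sum_{a\in P,\ a<\xi}\frac{A(a)}{(\xi-a)^{2+\g}}+\sum_{a\in P,\ a>\xi}\frac{B(a)}{(a-\xi)^{2+\g}}.$$
The function $H$ has at most countably many zeros.
\end{lemma}

\begin{proof}
For $t\in(-1/2,1/2]$, let $\psi_h(t)$ be $A_ht^{-2-\g}$ if $t>0$ and $B_h|t|^{-2-\g}$ if $t<0$. Regard $\psi_h$ as a function on $\T$. By \eqref{asy}, for each $\tau>0$,
$$\Big|f''(v)-\sum_h\psi_h(v-a_h)\Big|\leq\tau\sum_h\|v-a_h\|^{-2-\g}+C_\tau.$$
Sum this along the orbits of length $m$ of $w$ and of $w+\beta$, and divide by $q^{2+\g}$. The constants $C_\tau$ contribute $O(q^{-1-\g})$. By Lemma \ref{lem.unmatched}(a), the rescaled singular points at distance more than $D$ from $\xi$ contribute $O(D^{-1-\g})$, uniformly in $q$. The remaining, boundedly many, points converge to points of $P$. Letting $q\to\infty$, then $D\to\infty$ and $\tau\to0$, gives the convergence.

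By Lemma \ref{lem.unmatched}(b), the set $P_1\setminus P'_1$ is unbounded in both directions. At each of its points,
$$A(a)=-A_1+\sum_{h\geq2}e_hA_h\qquad\text{with }e_h\in\{-1,0,1\},$$
and this is non-zero by \eqref{dist}.

Let $(\xi_-,\xi_+)$ be a component of $\R\setminus P$. Let $a^*\leq\xi_-$ be the largest point of $P$ with $A(a^*)\neq0$. On this component, $H$ coincides with
$$\sum_{a\leq a^*}\frac{A(a)}{(\xi-a)^{2+\g}}+\sum_{a\geq\xi_+}\frac{B(a)}{(a-\xi)^{2+\g}}.$$
This function is real analytic on $(a^*,\xi_+)$, since the series converge uniformly in a complex neighbourhood of each point of that interval. It is unbounded as $\xi\to a^*$, so it is not identically zero. Its zeros are therefore isolated.
\end{proof}

The set $F$ is uncountable, and it has only countably many isolated points. So it has a non-isolated point $\xi_0\notin P$ with $H(\xi_0)\neq0$. Choose a compact interval $I$ around $\xi_0$, disjoint from $P$, on which $H$ does not vanish. Choose three distinct points of $F$ in the interior of $I$.

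These are limits of points at which $|\varphi_q|\leq q^{\g'-\g}$. The second divided difference of $\varphi_q$ at the three approximating points therefore tends to $0$. But it equals $\varphi_q''(\xi)/2$ for some $\xi\in I$, and by Lemma \ref{lem.limit} this stays away from $0$. This contradiction proves Proposition \ref{prop.large}, and completes the proof of Theorem \ref{thm.msj}. \qed

\appendix

\section{Proofs of Proposition \ref{prop.full} and Lemma \ref{lem.arith}}\label{app}

\begin{proof}[Proof of Proposition \ref{prop.full}]
If $b_1,b_2,\dots$ are the partial quotients of $\a$, then $0\leq\ell_n\leq\log(1+b_{n+1})$. So numbers of bounded type belong to $\cL$. The function $\a\mapsto\log^2(1+b_1)$ is integrable for the Gauss measure, which is equivalent to Lebesgue measure. The ergodic theorem for the Gauss map then shows that almost every $\a$ belongs to $\cL$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.arith}]
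(a) We have $\ell_n=O(\sqrt n)$ and $q_n\geq2^{(n-1)/2}$. Hence $\ell_n=o(\log q_n)$. If $q_n\leq L<q_{n+1}$ and $0<|l|\leq L$, then $\|l\a\|>1/(2q_{n+1})=L^{-1-o(1)}$.

(b) Write $|n|=\sum_ie_iq_i$, with integers $0\leq e_i\leq q_{i+1}/q_i$, where the sum runs over the $O(\log L)$ indices with $q_i\leq L$. By (a), $\sum_ie_i\leq L^{o(1)}$. Apply the Denjoy--Koksma inequality $|g^{(q_i)}-q_i\int g|\leq\operatorname{Var}g$ to each block.

(c) Put $v_n=\sum_{i\geq0}2^{-|i-n|}\ell_i$. By the Cauchy--Schwarz inequality, $\sum_{i\leq2J}\ell_i=O(J)$. Together with $\ell_i=O(\sqrt i)$, this gives $\sum_{n\leq J}v_n=O(J)$. So $v_n$ is bounded along an infinite set of indices. Along that set, $\ell_{n+i}\leq2^{|i|}v_n$ is bounded for each fixed $i$.
\end{proof}

\end{document}
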